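\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{KTD}{Koopman--Takens theorem for diffeomorphisms}
\newtheorem*{TT}{Tower theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}^1_\mu(M)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title{A Koopman--Takens theorem for diffeomorphisms: Generic conservative systems of zero entropy have rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For which differentiable systems do linear combinations of time-delayed observations approximate every square-integrable function? We answer this for $C^1$-generic volume-preserving diffeomorphisms of closed connected manifolds. If the entropy is positive, no observable has this property. If it is zero, the system is rigid and of rank one, and a generic and prevalent set of smooth observables has it. The main step carries the classical cyclic approximation of measure-preserving homeomorphisms over to the $C^1$ topology: away from dominated splittings, a small perturbation creates one periodic set whose small, disjoint iterates fill almost the whole manifold.
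\end{abstract}

\section{Introduction}

Let $T$ be an invertible map preserving a probability measure $\mu$, and let $f\in L^2_\mu$ be an observable. The least squares linear filter, or Wiener filter, forecasts the series $f(T^tx)$ by a linear combination of its last $q$ values. For ergodic $T$ and unlimited data, it projects $f\circ T$ orthogonally onto
\[
\cK_q=\operatorname{span}\{f,f\circ T^{-1},\dots,f\circ T^{-q+1}\}.
\]
Following Koltai and Kunde \cite{KK}, we call $f$ \emph{predictive} if $\bigcup_q\cK_q$ is dense in $L^2_\mu$, and \emph{weakly predictive} if its closure contains $f\circ T$.

They proved that a generic $L^2$ observable is predictive for a generic measure-preserving transformation or homeomorphism. This is a linear counterpart of the delay embedding theorem of Takens \cite{Ta}. That theorem, however, concerns diffeomorphisms, smooth observables and the $C^1$ topology. We determine what is true in this setting.

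Throughout, $M$ is a closed connected manifold of dimension $d\ge2$ with a smooth probability volume $\mu$. The space of $\mu$-preserving $C^1$ diffeomorphisms, with the $C^1$ topology, is denoted by $\Diff$. The remaining terms are recalled in section~\ref{sec:filter}.

\begin{KTD}
For a generic $T\in\Diff$ the following are equivalent.
\begin{enumerate}[(a)]
\item $T$ has no dominated splitting.
\item $T$ has zero entropy with respect to $\mu$.
\item $T$ is rigid and of rank one. In particular, it is ergodic and has simple singular spectrum.
\item For every $0\le k\le\infty$, the predictive observables are generic and prevalent in $C^k(M,\R)$.
\item Some observable in $L^2_\mu$ is predictive.
\item Every observable in $L^2_\mu$ is weakly predictive.
\end{enumerate}
If the tangent bundle has no proper nonzero continuous subbundle, then a generic pair $(T,f)\in\Diff\times C^k(M,\R)$ is predictive. This applies to even-dimensional spheres and to surfaces of nonzero Euler characteristic.
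\end{KTD}

The substantial implication is (a)$\Rightarrow$(c). Let $\cN\subset\Diff$ be the interior of the set of maps without a dominated splitting.

\begin{TT}
For every $\ep>0$, the following maps are dense in $\cN$: smooth maps $T$ for which there are a compact set $F$ and an integer $\ell$ such that $T^\ell F=F$, and $F,TF,\dots,T^{\ell-1}F$ are disjoint, have diameter less than $\ep$, and have total measure greater than $1-\ep$.
\end{TT}

These statements relate to earlier work in three ways.

(i) For homeomorphisms, generic ergodicity is due to Oxtoby and Ulam \cite{OU}, and generic simple singular spectrum to Katok and Stepin \cite{KS}. The modern proofs use cyclic permutations of small cubes, following Lax and Alpern \cite{AP}. The perturbations involved are not $C^1$ small.

(ii) Avila, Crovisier and Wilkinson \cite{ACW}, extending the Ma\~n\'e--Bochi theorem \cite{Bo}, proved that a generic element of $\Diff$ either has only zero Lyapunov exponents or is nonuniformly Anosov and ergodic. They also ask whether periodic approximation is possible in the zero entropy case.

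(iii) The recent preprint \cite{GE} proves that ergodicity is generic in $\Diff$. Rank one is much stronger, and our theorem contains the zero entropy case of that result. The preprint uses independent random diffeomorphisms supported in balls of different radii, as we do in section~\ref{sec:hit}. We need a quantitative statement in which part of the manifold is left untouched, so we give a full proof and use no result of \cite{GE}.

The proof of the Tower theorem starts from a small periodic ball on which the return map is the identity. We lay a long thin pipe in it. A random perturbation outside the pipe makes most orbits pass through it, in a time comparable to the inverse of its flux. After a preliminary reduction of the Lyapunov exponents, the logarithm of the distortion acquired between two passages is a small fraction of the duration of one passage. We show that a distortion $2^m$ can be undone, and the returning pieces arranged into one cycle, in time $O(m)$. A small perturbation inside the pipe therefore suffices.

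Section~\ref{sec:filter} derives predictiveness from rank one and rigidity. Section~\ref{sec:cube} constructs the rearrangement used in the pipe, and section~\ref{sec:hit} the random perturbation. Both theorems are proved in section~\ref{sec:gen}, and section~\ref{sec:out} discusses their limits.

\section{The least squares filter for rigid rank one systems}\label{sec:filter}

\subsection{Preliminaries}

A property is \emph{generic} if it holds on a dense G$_\delta$ set. A subset of a vector space is \emph{prevalent} if there is a finite-dimensional subspace such that the subset contains almost every point of each of its translates \cite{SYC}.

The Koopman operator is $\cU f=f\circ T$. The map $T$ is \emph{rigid} if $\cU^{\ell_k}\to\id$ strongly for some $\ell_k\to\infty$. It has \emph{rank one} if there are towers of disjoint sets $F_k,\dots,T^{\ell_k-1}F_k$ such that every measurable set is approximated, as $k\to\infty$, by unions of their levels.

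A \emph{dominated splitting} is a continuous invariant splitting $E_1\oplus E_2$ of the tangent bundle into nonzero subbundles with $\|DT^j|_{E_2}\|\,\|(DT^j|_{E_1})^{-1}\|<1$ everywhere, for some $j$. Having one is an open condition.

\subsection{Smooth predictive observables are prevalent}

\begin{proposition}\label{p:filter}
Let $T\in\Diff$ be rigid and of rank one. Then every $f\in L^2_\mu$ is weakly predictive. There is $p\in C^\infty(M,\R)$ such that, for every $f\in L^2_\mu$, the observable $f+tp$ is predictive for all but countably many $t\in\R$.
\end{proposition}

\begin{proof}
Since $\cU^{j-\ell_k}f\to\cU^jf$, the closure of $\bigcup_q\cK_q$ contains $\cU^jf$ for all $j\in\mathbb Z$. This gives weak predictiveness. Rank one implies simple spectrum \cite[section~3.5]{KK}, so a unitary map $f\mapsto\hat f$ onto some $L^2(\sigma)$ turns $\cU$ into multiplication by $z$. It follows that $f$ is predictive exactly when $\hat f\ne0$ almost everywhere.

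Take real smooth functions $\phi_j$ with dense span and $\|\phi_j\|_{C^j}\le2^{-j}$. Put $p=\sum t_j\phi_j$, with independent $t_j$ uniform in $[0,1]$. For almost every $z$ the numbers $\hat\phi_j(z)$ are summable and not all zero, so $\hat p(z)\ne0$ almost surely. By Fubini's theorem, some $p$ has $\hat p\neq0$ almost everywhere. The sets $\{\hat f+t\hat p=0\}$ are then essentially disjoint, and only countably many have positive measure.
\end{proof}

The predictive pairs form a G$_\delta$ subset of $\Diff\times C^k(M,\R)$. Indeed, it is an open condition that some linear combination of the functions $f\circ T^{-i}$, $i\geq0$, has distance less than $1/l$ from $\phi_j$.

\section{Turning a return map into a cycle}\label{sec:cube}

Fix a small $\kappa>0$. In this section constants $C$ may depend on $d$ and $\kappa$, while those in $O(\kappa)$ and $O(\sqrt\kappa)$ depend only on $d$. Put $I=(0,1)^d$ and $I^+=(-\kappa,1+\kappa)^d$. An \emph{$r$-cell} is an open cube of the grid $r\mathbb Z^d$, where $r$ is a power of two. Its \emph{core} is the concentric closed cube with $1-\kappa$ times its volume.

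\subsection{Moves}

\begin{definition}[Move]
A \emph{move of cost $k$} in an open set $U\subset\R^d$ is the time-$k$ map of a time-dependent, smooth, divergence-free vector field with compact support in $U$ and spatial derivative of norm at most one. Finitely many jumps in time are allowed.
\end{definition}

Cost is additive under composition and invariant under dilation. Moves with disjoint supports can be performed simultaneously.

A move $H$ can be \emph{spread along an orbit}. Suppose that $U,TU,\dots,T^{L-1}U$ are disjoint, and cut the flow into equal time intervals, so that $H=H_{L-1}\cdots H_0$. Replace $T$ on $T^tU$ by $T^{t+1}H_tT^{-t}$. The $L$-th iterate on $U$ becomes $T^LH$. This perturbation has $C^1$ size $O(k/L)$, provided $\|DT^t\|$ and $\operatorname{diam}(U)\|D^2T^t\|$ are bounded on $U$ for $t\le L$.

The next lemma is proved in Appendix~\ref{app}. We use it after rescaling $r$-cells to $I$.

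\begin{lemma}\label{l:rearr}
Let $(e_i)$ and $(e_i')$ be finite families of smooth volume-preserving embeddings $I\to\R^d$, with disjoint images within each family. Suppose that $e_i$ and $e_i'$ have the same orientation, and that $|e_i-e_i'|$ and the derivatives of orders $1$ to $10$ of all the maps are at most $C_0$. Then there is a move $H$ with $He_i=e_i'$ on the core of $I$ for all $i$. It has cost at most $C$ and is supported within distance $C$ of $\bigcup e_i(I)$, where $C=C(C_0,\kappa,d)$. If the embeddings are affine, then $H-\id$ and each of its derivatives are bounded in terms of the same data.
\end{lemma}

Suppose that space is tiled by sets of volume $r^d$, and that finitely many disjoint sets of this volume are given. Any $j$ of them overlap at least $j$ tiles. Hall's marriage theorem therefore assigns to them distinct tiles which they overlap. This observation goes back to Lax.

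\begin{lemma}\label{l:insert}
Let $U$ be bounded and open, and let $E\in SL_d(\R)$ with $\|E\|\le2$. There is a move $H$ in $U$ of cost at most $C$, with $\|D^j(H-\id)\|\le C_jr^{1-j}$ for $j\geq0$, such that $DH=E$ on the core of every $r$-cell at distance at least $Cr$ from $\R^d\setminus U$.
\end{lemma}

\begin{proof}
Match these cells with tiles of the image of the grid under $E$, and apply Lemma~\ref{l:rearr}.
\end{proof}

\subsection{A map that mixes in logarithmic time}

Katok \cite{Ka} constructed a smooth area-preserving Bernoulli diffeomorphism of the disc with nonzero Lyapunov exponents, which agrees with the identity to infinite order on the boundary. Transport it to a smooth closed disc in $(0,1)^2$ of area greater than $1-\kappa$, and extend it by the identity. The resulting map $\Phi$ is a move in $(0,1)^2$, because the compactly supported area-preserving diffeomorphisms of an open disc form a connected group \cite{Sm,Mo}.

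Let $\Phi_i$ act on $I$ by $\Phi$ in the coordinates $i,i+1$. Cutting off the Hamiltonian in the other coordinates makes $\Phi_i$ a move in $I^+$.

\begin{lemma}\label{l:mix}
For every small $r$ there is $k\le C\log(1/r)$ such that, summing over the $r$-cells of the square,
\[
\sum_{a,b}\bigl|\operatorname{area}(a\cap\Phi^{-k}b)-\operatorname{area}(a)\operatorname{area}(b)\bigr|=O(\kappa).
\]
\end{lemma}

\begin{proof}
This is a weak Bernoulli argument, cf.\ \cite{Le}. We work with normalized area on the disc, since its complement contributes $O(\kappa)$. Pesin theory \cite{Pe,LY} provides measurable partitions $\xi^u,\xi^s$ whose atoms are bounded pieces of unstable and stable leaves and contain a leaf neighborhood of almost every point. The $\sigma$-algebras of $\Phi^{-j}\xi^s$ decrease to the Pinsker algebra, which is trivial here.

By absolute continuity of the two laminations, the joint law of $(\xi^u(y),\xi^s(y))$ has a density with respect to the product of its marginals. Apply reverse martingale convergence to this density in the second variable. It shows that the total variation distance between the law of $(\xi^u(y),\xi^s(\Phi^jy))$ and the product of its marginals tends to zero.

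For $j=\lceil C\log(1/r)\rceil$, the atoms of $\Phi^{-j}\xi^u$ and $\Phi^j\xi^s$ have diameter at most $r^2$, except with probability $o(1)$. Up to probability $o(1)$, the cell of $x$ is thus determined by $\xi^u(\Phi^jx)$, and the cell of $\Phi^{3j}x$ by $\xi^s(\Phi^{2j}x)$. Take $k=3j$.
\end{proof}

\subsection{The cost is linear in the logarithm of the distortion}

\begin{proposition}\label{p:cycle}
Let $m$ be large, and let $U\subset I$ be a union of $2^{-m}$-cells of volume $1-O(\kappa)$. Let $R:U\to I$ be a smooth volume-preserving embedding whose derivatives of orders $1$ to $10$ are at most $2^m$. Then there is a move $H$ in $I^+$ of cost at most $Cm$ such that $HR$ cyclically permutes a family of disjoint closed cubes in $U$ of total volume $1-O(\sqrt\kappa)$.
\end{proposition}

\begin{proof}
\textbf{1. Removing the distortion.}
Let $A\in SL_2(\R)$. Use a shear $E$ that adds a multiple of the most expanded coordinate of $A$ to the most contracted one. With $\|E\|\le2$, the norm of $A^{-1}EA$ then takes every value in $[1,\|A\|^2]$. So every element of $SL_2(\R)$ of norm at most $\|A\|$ has the form $OA^{-1}EAO'$, with rotations $O,O'$.

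Since $\Phi$ has a positive exponent, there is $k\le Cm$ with $\|D\Phi^k\|\ge2^{dm}$ outside a set of area $2\kappa$. Let $G_1,\dots,G_{2d-2}$ be the maps $\Phi_1^k,\Phi_1^{-k},\dots,\Phi_{d-1}^k,\Phi_{d-1}^{-k}$. The inverse of the diagonal factor in the singular value decomposition of $DR(x)$ is a product of $d-1$ unimodular diagonal matrices, acting in the planes $(i,i+1)$ and having norm at most $2^{dm}$. Hence, for $x$ outside a set of volume $O(\kappa)$, there are $E_j\in SL_d(\R)$ of norm at most two such that
\begin{equation}\label{e:orth}
E_{2d-2}\,DG_{2d-2}\cdots E_1\,DG_1\,E_0\,DR(x)\quad\text{is orthogonal.}
\end{equation}
The derivatives are taken along $Rx,G_1Rx,\dots$

Let $b=2^{-C_1m}$ with $C_1$ large. In each $b$-cell $c$ containing such a point, choose one, together with its matrices $E_j$. Apply Lemma~\ref{l:insert} at scale $b^2$ to $E_j$ and the set $G_j\cdots G_1R(c)$. For fixed $j$ these sets are disjoint, so we obtain one move $I_j$ of bounded cost. It preserves each of the sets and has derivative $E_j$ on a fraction at least $1-2\kappa$ of it. Put $H_1=I_{2d-2}G_{2d-2}\cdots G_1I_0$.

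All these sets have diameter at most $2^{Cm}b$, with $C$ independent of $C_1$. By \eqref{e:orth} and preservation of volume, $\|D(H_1R)\|\le2$ outside a set of volume $O(\kappa)$.

Choose $r=2^{-C_2m}$ such that the derivatives of $H_1R$ up to order ten are at most $1/r$, and put $N=r^{-d}$. Let $\cA$ be the set of $r$-cells containing a point where $\|D(H_1R)\|\le2$. On these cells the rescaled derivatives are bounded. Hall's theorem and Lemma~\ref{l:rearr} give a move $H_2$ of bounded cost and an injection $\pi$ of $\cA$ into the $r$-cells of $I$, such that $H_2H_1R$ maps the core of $a$ isometrically onto the core of $\pi(a)$. We have $|\cA|=(1-O(\kappa))N$.

\textbf{2. Obtaining a permutation.}
Now take $k$ from Lemma~\ref{l:mix}. Let $g_1,\dots,g_L$ consist of $k$ copies of each of $\Phi_1,\dots,\Phi_{d-1}$, followed by the inverses of these maps in reverse order. Then $L\le Cm$. Form a directed graph with vertices $(a,t)$, where $a$ is an $r$-cell and $0\le t\le L$. Join $(a,t-1)$ to $(a',t)$ if $g_t(a)$ overlaps $a'$.

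On each block of $k$ steps, the orbit of a uniformly distributed point defines a random path. Concatenate the blocks, drawing a new uniform point of the current cell between blocks. The position is uniform at every time, and the transition matrix from time $0$ to time $L$ has the form $\Pi\Pi^{\mathsf T}$. Here $\Pi$ is the product of the doubly stochastic matrices of the first $d-1$ blocks.

Multiplication by a doubly stochastic matrix does not increase the sum of the absolute values of the entries. By Lemma~\ref{l:mix}, the rows of $\Pi$ thus have average $\ell^1$ distance $O(\kappa)$ from the uniform distribution. Call a cell good if its row has distance at most $\sqrt\kappa$. For $u,v\geq0$ we have $uv\ge\min(u,1)+\min(v,1)-1$, and therefore
\[
\Pi\Pi^{\mathsf T}(a,a')\ge(1-2\sqrt\kappa)/N\qquad\text{for good }a,a'.
\]
Remove from $\cA$ the $O(\sqrt\kappa)N$ cells for which $a$ or $\pi(a)$ is not good. Add a return edge from $(a,L)$ to $(\pi(a),0)$ for each remaining $a$.

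Weight each path by $N$ times its probability, so that each vertex carries weight one. For each $a,a'\in\cA$, keep weight exactly $(1-2\sqrt\kappa)/N$ on the paths from $\pi(a)$ to $a'$, and discard everything else. The return edges complete this to a circulation. Each vertex carries at most one, and the return edges together carry $(1-O(\sqrt\kappa))N$.

By the integrality theorem for network flows, an integer circulation does at least as well. So there is $\cA'\subset\cA$ with $|\cA'|=(1-O(\sqrt\kappa))N$ and vertex-disjoint paths from $\pi(\cA')$ onto $\cA'$. Follow each $g_t$ by a move from Lemma~\ref{l:rearr} which places every core in the next cell of its path. The total cost is at most $Cm$. The return map now permutes the cores of $\cA'$.

\textbf{3. Merging the cycles.}
Rescale so that $r=1$, and take a Euclidean minimal spanning tree on the centers of the cells in $\cA'$. The open ball having an edge $e$ as diameter contains no vertex. For $y\in e$, the distance $\delta(y)$ to the nearer end of $e$ is therefore the distance to the whole vertex set.

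Only boundedly many edges $e'$ with $|e'|\ge|e|$ come within $10|e|$ of $e$. Indeed, each has an end within $22|e|$ of a fixed end of $e$. Suppose that two of them had these ends within $|e|/10$ of each other, and unit directions from these ends within $1/10$. The two segments joining corresponding ends would then be shorter than the longer edge, and one of them could replace it in the tree.

Coloring greedily from long to short edges, we thus need boundedly many colors to ensure that edges $e,e'$ of one color have distance at least $10\min(|e|,|e'|)$. The spindles $S_e=\bigcup_{y\in e}B(y,\delta(y)/10)$ of one color are disjoint. To see this, let $a$ be an end of the shorter edge $e$, and let $y\in e'$. Then $|a-y|\ge\max(\delta(y),10|e|)$, so $B(y,\delta(y)/10)$ has distance at least $9|e|$ from $a$.

For any set of edges of one color, a move of cost $Cm$ exchanges the cores at their ends and fixes all other cores. For edges of bounded length this is Lemma~\ref{l:rearr}. For a long edge, use that lemma to bring the two cores a bounded distance into $S_e$. Exchange them there by $O(\log|e|)$ local translations of bounded cost, each over a fixed fraction of $\delta$, passing each other near the midpoint. Then use the lemma again.

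Finally, go through the edges color by color. Whenever the ends of an edge lie in different cycles of the current permutation, compose with their transposition, which merges these cycles. As the tree is connected, one cycle remains.
\end{proof}

\section{Most orbits can be made to find a small set}\label{sec:hit}

\subsection{Islands}

\begin{definition}[Island]
An \emph{island} of a smooth $T_0\in\Diff$ consists of balls $B,T_0B,\dots,T_0^{p-1}B$ with disjoint closures such that $T_0^p=\id$ on $B$.
\end{definition}

After shrinking $B$, choose coordinates in which $B=\{|x|<4\}$ and $\mu$ is a multiple of Lebesgue measure. Transport them to the other balls by $T_0$. Regions and vector fields described in these coordinates are understood to be copied to all $p$ balls. We use a Riemannian metric with volume $\mu$ that is a constant multiple of the Euclidean metric on the island.

Fix a smooth divergence-free field $\Xi$, compactly supported in $B$, with these properties:
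\begin{itemize}
\item it equals $e_1$ on $\{1/2\le|x|\le3\}$;
\item it vanishes on a cube $Q$ centered at $0$;
\item its first component is nonnegative on $\{|x|\le3\}$.
\end{itemize}
For example, writing $x=(x_1,y)$, take $(1-\chi(x_1)\operatorname{div}w(y),\chi'(x_1)w(y))$ and cut off a potential for $e_1$ beyond radius three. Here $0\le\chi\le1$ is a bump function equal to one near $0$, and $w$ has small support and $\operatorname{div}w\le1$, with equality near $0$.

For a large integer $J$ put
\[
\rho=2^{-J},\qquad \eta=J^{-2},\qquad n=J^9,\qquad \alpha=n^{-2}.
\]
Let $Y\supset X\supset X'$ be the complements in $M$ of the open balls of radii $1-\alpha^{5/2}$, $1$ and $1+\alpha^{5/2}$. The set $X$ is connected.

\begin{proposition}\label{p:hit}
Let $K>0$, and let $J$ be sufficiently large. Let $W$ be any smooth divergence-free field with compact support in $B$ and $|W|\le\alpha^3$, and let $\theta$ be the time-one map of $\alpha\Xi+W$. Let
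\[
V\subset Y\cap\{|x|\le1+2\alpha,\ x_1\ge1/2\},\qquad \mu(V)=\rho^{1/2}.
\]
Then there is a smooth volume-preserving diffeomorphism $h$, supported in $Y$, with $d_{C^1}(h,\id)\le C/J$ and $\|h\|_{C^{10}}\le\rho^{-C}$, such that the following holds. Under $T_0\theta h$, all points of $Y$ outside a set of measure $11/K$ visit $V$ at one of their first $\lceil K/\mu(V)\rceil$ returns to $Y$.
\end{proposition}

The rest of this section proves the proposition. Constants are independent of $J,W,V$. The letter $\Lambda$ denotes quantities bounded by $\exp(C\log^2J)$, so that $\Lambda\le\rho^{-o(1)}$.

Let $S:Y\to Y$ be the first return map of $T_0\theta$. It preserves $\mu$. Let $s_0$ be a power of two comparable to $\alpha^3$. A \emph{path} is a sequence in $Y$ of at most $7n$ steps, each consisting of a displacement by at most $s_0$ followed by $S$.

\begin{itemize}
\item[(P)] A path that meets $V\cup(Y\setminus X')$ stays in $\{|x|<3\}$, and its first coordinate increases by at least $\alpha/2$ in every step. The times at which it is outside $X'$ lie in an interval of length five. A path starting in $V$ lies in $X'\setminus V$ from time ten on.
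\end{itemize}

Indeed, in the shell $\{1/2\le|x|\le3\}$ one iterate is $x\mapsto x+\alpha e_1+O(\alpha^3)$, and $n\alpha\to0$. An orbit that crosses $\{|x|<1/2\}$ leaves $Y$ on the left and comes back on the right. In the shell, successive increments of $|x|^2$ grow by at least $\alpha^2$, which is much more than the width of $Y\setminus X'$.

\subsection{The random perturbation}

For each dyadic $s\in[\rho,s_0]$ choose a maximal $s/10$-separated subset of $X$. Around each of its points take a volume-preserving chart that is isometric at the center, with derivatives bounded uniformly. In this chart, a \emph{kick of scale $s$} is a random volume-preserving diffeomorphism supported in the ball of radius $2s$. On the ball of radius $s$ it is a translation by a uniform random vector of length at most $\eta s$. We obtain it by cutting off a potential of the translation field, so its displacement has $j$-th derivatives at most $C_j\eta s^{1-j}$. All kicks are independent.

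Divide the kicks of each scale into boundedly many layers with disjoint supports. Let $h$ be the composition of all layers, applied from coarse to fine. There are $O(J)$ layers. Hence $h$ has the norm bounds of the proposition, and all partial compositions are $2$-bi-Lipschitz. The kicks of scale at most $s$ together move points by at most $C\eta s$.

Write $h=h_*h_\omega$, where $h_*$ consists of the kicks of scale $\rho$ and $\omega$ denotes all the others. For a kick $b$ of scale $s$, let $B_b$ be the ball of radius $s/2$ in its chart, and let $G_b$ be the mean of a function $G$ on $B_b$. The following facts hold for $h$, and also for $h_\omega$ when $s>\rho$.

\begin{itemize}
\item[(K1)] Given the kicks of scale greater than $s$, the images of $20s$-separated points depend on disjoint sets of kicks.
\item[(K2)] Under the same conditioning, the image of $x\in X'$ has density at most $C(\eta s)^{-d}$.
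\item[(K3)] Fix all kicks except $b$, and draw $b$ twice independently to obtain $h',h''$. For $q=1,2$,
\[
\E\|G\circ h'-G\circ h''\|_q^q\ge c\eta^q\int_{B_b}|G-G_b|^q .
\]
\end{itemize}

The first follows from the displacement bound. For the second, condition on all kicks except one of scale $s$ that acts on the point as a translation. In the third, the later layers are bi-Lipschitz, preserve volume and move points by $O(\eta s)$. So the left side is at least $c(\eta s)^{-d}$ times the integral of $|G(x)-G(y)|^q$ over $x,y\in B_b$ with $|x-y|\le c\eta s$. Now divide each segment in $B_b$ into $O(1/\eta)$ such steps.

Given $\omega$, consider the Markov chain $x_{t+1}=Sh_*h_\omega x_t$ in which $h_*$ is drawn anew at every step. Its Markov operator $P=P_\omega$ preserves $\mu$. Unless stated otherwise, $x_0$ is distributed according to $\mu|_Y$, which we do not normalize.

\subsection{Close returns are rare}

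\begin{lemma}\label{l:loop}
For $1\le t\le6n$ and $\rho\le s\le s_0$, averaging also over $\omega$,
\begin{equation}\label{e:loop}
\Prob(\dist(x_0,x_t)\le40s)\le\Lambda s^d .
\end{equation}
\end{lemma}

\begin{proof}
Consider nonrandom nonnegative kernels, bounded by $C(\eta\rho)^{-d}$, whose integrals in either variable are at most one. Let $A(\ell)$ be the supremum of
\[
\E\int_{(X')^j}\prod_{i\in\mathbb Z/j}k_i(h_\omega x_i,x_{i+1})\,dx
\]
over $1\le j\le\ell$ and all such kernels $k_i$.

By (P), a path as in \eqref{e:loop} lies in $X'$. There its transition density has the form $k(h_\omega x,y)$. Composing such a kernel with $cs^{-d}\mathbf 1_{\dist\le40s}$ gives another one. So the probability in \eqref{e:loop} is at most $Cs^dA(t)$.

Define the \emph{separation scale} of a finite sequence as the largest dyadic $s\in[\rho,s_0]$ for which it is $20s$-separated, or as $\rho$ if there is none. Split the integral according to this scale. By (K1) and (K2), any one factor can be replaced by $C(\eta s)^{-d}$. For $s=\rho$ this follows from the bound on the kernels.

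The scale $s_0$ thus contributes at most $C(\eta s_0)^{-d}$. For $s<s_0$, some two points are within $40s$ of each other, and they divide the cycle into two arcs. Replace a factor of the longer arc and integrate out the rest of that arc. What remains is at most $Cs^dA(\ell/2)$. Summing over pairs and scales gives
\[
A(\ell)\le C(\eta s_0)^{-d}+C\ell^2J\eta^{-d}A(\ell/2),
\]
where $A(\ell)=0$ for $\ell<1$. After $O(\log J)$ iterations, $A(6n)\le\Lambda$.
\end{proof}

\begin{lemma}\label{l:spread}
The Hilbert--Schmidt norm satisfies $\E\|P^{3n}\|_{HS}^2\le\Lambda$. For each starting point in $V$, the density of $x_{3n}$ given $\omega$ has expected squared $L^2$ norm at most $\Lambda$. Moreover, \eqref{e:loop} holds for all $t\ge1$.
\end{lemma}

\begin{proof}
\textbf{1. Two chains.}
Run two chains $(x_t),(y_t)$ from the same point, independently given $\omega$. By Lebesgue differentiation and Fatou's lemma, the first two claims follow from
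\begin{equation}\label{e:coll}
\Prob(\dist(x_{3n},y_{3n})\le u)\le\Lambda u^d\qquad\text{for small }u .
\end{equation}
By symmetry we may restrict to the event that the separation scale $s$ of $(y_t)_{t<3n}$ is at most that of $(x_t)_{t<3n}$.

Fix $s$. Reveal the path $(y_t)$, all kicks of $\omega$ whose supporting balls it meets, and all kicks of scale greater than $s$. The unrevealed kicks remain independent, with their original laws. Let $\bar P$ be the Markov operator in which they are redrawn at each step. By (K1), the law of $(x_t)$ agrees with that of the $\bar P$-chain on paths of separation scale at least $s$. We claim that
\begin{equation}\label{e:heat}
\text{the kernel of }\bar P^{3n}\text{ is at most }J^Cs^{-d}.
\end{equation}
By Lemma~\ref{l:loop}, a value $s<s_0$ has probability at most $\Lambda s^d$. For a start in $V$, only $s=s_0$ occurs, by (P). So \eqref{e:heat} implies \eqref{e:coll} in both cases.

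\textbf{2. A Hardy inequality.}
For $F\in L^2(Y)$ put $G=F\circ S$ and
\[
\mathcal V=\|F\|_2^2-\|\bar PF\|_2^2=\int\operatorname{Var}G(hx)\,d\mu(x).
\]
A point meets at most one kick in each layer, and conditioning on the other layers reduces the mean variance. Thus (K3) gives
\begin{equation}\label{e:osc}
\sum_{b\text{ unrevealed}}\int_{B_b}|G-G_b|^2\le CJ\eta^{-2}\mathcal V .
\end{equation}
The set $Z=\{h_\omega y_t:t<3n\}$ is known, and it is $10s$-separated if $s>\rho$. A kick of scale $s'\le s$ is unrevealed if $s'=\rho$, or if its center has distance at least $3s'$ from $Z$.

Let $X''$ be the $s_0$-neighborhood of $X'$. Cover each $x\in X''$ by an unrevealed ball $B_b$ whose scale is $\dist(x,Z)/4$, rounded down to a power of two and truncated to $[\rho,s]$. Only $O(J)$ balls of scale less than $s$ occur near each point of $Z$. Moving radially away from that point, join each of them to a ball of scale $s$ by a chain of $O(J)$ such balls. The scales in the chain are nondecreasing, and consecutive balls overlap in a fixed fraction of their volumes. Compare the means $G_b$ along the chains. With \eqref{e:osc} this gives
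\[
\int_{X''}G^2\le L\bigl(\mathcal V+s^{-d}\|F\|_1^2\bigr),\qquad L=CJ^7 .
\]

\textbf{3. Iteration.}
We use Nash's method \cite{Na}. Put $\Pi=\mathbf 1_{X'}\bar P$ and $\gamma=1/(L+1)$. We have $\|\Pi F\|_2^2\le\int_{X''}G^2$ and $\mathcal V\le\|F\|_2^2-\|\Pi F\|_2^2$. Hence
\[
\|\Pi F\|_2^2\le(1-\gamma)\|F\|_2^2+s^{-d}\|F\|_1^2 .
\]
Apply this to $\Pi^*F$, and use $2\|\Pi^*F\|_2^2\le\|F\|_2^2+\|\Pi\Pi^*F\|_2^2$. The same inequality follows for $\Pi^*$, with $(1+\gamma)^{-1}$ in place of $1-\gamma$.

The kernel of $\Pi$ is at most $C(\eta\rho)^{-d}$, and $n\gamma\ge cJ^2$. So the rows and columns of $\Pi^j$ have squared $L^2$ norm at most $J^Cs^{-d}$ for $j\ge n/3$. By Cauchy--Schwarz, the kernel of $\Pi^n$ is at most $J^Cs^{-d}$. By (P), each path of length $3n$ spends one of its thirds in $X'$. Thus, as kernels,
\[
\bar P^{3n}\le\Pi^n\bar P^{2n}+\bar P^n\Pi^n\bar P^n+\bar P^{2n}\Pi^n,
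\]
which proves \eqref{e:heat}.

Finally, for $t\ge6n$ the trace norm of $P^t$ is at most $\|P^{3n}\|_{HS}^2$. The kernel $\mathbf 1_{\dist\le40s}$ has operator norm at most $Cs^d$. Taking the trace of the product gives \eqref{e:loop}.
\end{proof}

\subsection{There are no large almost invariant sets}

Let $r$ be a power of two comparable to $\rho^{1/(40d)}$, and put $\delta=r^{7d}$. The next proof compares two counts of local modifications, in the spirit of Burton and Keane \cite{BK}.

\begin{lemma}\label{l:cut}
With probability $1-o(1)$, every $A\subset Y$ with $\|\mathbf 1_A-P\mathbf 1_A\|_1\le\delta$ satisfies $\min\{\mu(X'\cap A),\mu(X'\setminus A)\}\le r^{1/2}$.
\end{lemma}

\begin{proof}
In this proof $b$ ranges over the $O(r^{-d})$ kicks of scale $r$. Let $U_b$ be the preimage of the supporting ball of $b$ under the preceding layers. These sets have diameter at most $10r$ and bounded overlap. Call a pair of functions $v,w:Y\to[-1,1]$ admissible for $b$ if
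\[
w=0\text{ outside }U_b,\qquad \|v-Pv-w\|_2^2<3\delta,\qquad \|v\|_2^2-\|Pv\|_2^2<3\delta .
\]
Let $\beta_b(\omega)$ be the supremum of $\|w\|_2^2$ over admissible pairs.

\textbf{1. Upper bound.}
Put $k=3nJ$ and $\Sigma=\id+\sum_{t=1}^{k-1}(P^t+P^{*t})$. Let $(v,w)$ and $(v',w')$ be admissible. Cauchy--Schwarz for the positive operator $\id-P^*P$ gives
\[
\langle v,w'\rangle+\langle w,v'\rangle-\langle w,w'\rangle=O(\sqrt\delta).
\]
Substitute $v=\sum_{t<k}P^tw+P^kv+O(k\sqrt\delta)$, and likewise for $v'$. We obtain
\begin{equation}\label{e:rank}
\langle\Sigma w,w'\rangle=-\langle P^kv,w'\rangle-\langle w,P^kv'\rangle+O(k\sqrt\delta).
\end{equation}

Write $D=\|P^{3n}\|_{HS}^2$. Then $P^{3n}$ is within $1/2$ in norm of an operator of rank at most $4D$. So $P^k$ is within $2^{-J}=\rho$ of one of rank at most $4JD$.

Choose an admissible pair $(v_b,w_b)$ for each $b$, and form the matrix $\Gamma=(\langle\Sigma w_b,w_{b'}\rangle)$. By bounded overlap, $\|\Gamma\|\le Ckr^d$. By \eqref{e:rank}, all but $8JD$ of its singular values are at most $Cr^{-d}k\sqrt\delta$. Hence $\operatorname{tr}\Gamma\le CJDkr^d+Ckr^{3d/2}$. On the other hand,
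\[
\sum_b\|w_b\|_2^2\le\operatorname{tr}\Gamma+C\sum_{t=1}^{k-1}\Prob(\dist(x_0,x_t)\le10r\mid\omega).
\]
Lemma~\ref{l:spread} therefore gives $\E\sum_b\beta_b\le\Lambda r^d$.

\textbf{2. Lower bound.}
Suppose that $A$ violates the conclusion for $\omega$, and put $v=\mathbf 1_A$. Redraw the kick $b$ to obtain $\omega'$. The map $\sigma=h_\omega^{-1}h_{\omega'}$ is the identity outside $U_b$, and $P_{\omega'}v=(P_\omega v)\circ\sigma$. It follows that $(v,v-v\circ\sigma)$ is admissible for $b$ in the environment $\omega'$.

Put $G=v\circ h_\omega^{-1}$. As $G$ is an indicator function, $\beta_b(\omega')\ge\|G\circ h_\omega-G\circ h_{\omega'}\|_1$. The triangle inequality and (K3) give
\[
\sum_b\E(\beta_b(\omega')\mid\omega)\ge c\eta\sum_b\int_{B_b}|G-G_b|\ge c\eta r\inf_{t\in\R}\int_X|G-t|\ge c\eta r^{3/2}.
\]
The middle step is the $L^1$ Poincar\'e inequality on $X$, applied to the interpolation of the means $G_b$ by a partition of unity.

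Since $\omega'$ has the same law as $\omega$, the conclusion fails with probability at most $\Lambda r^{d-3/2}$. This tends to zero because $d\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hit}]
Put $\tau=\lceil K/\mu(V)\rceil$. Given $\omega$, let $u(x)$ be the probability that the chain started at $x$ avoids $V$ at times $1,\dots,\tau$. Then $\|u-Pu\|_1\le2\mu(V)$, so
\[
\int_0^1\|\mathbf 1_{u>t}-P\mathbf 1_{u>t}\|_1\,dt=\E\bigl(|u(x_1)-u(x_0)|\bigm|\omega\bigr)\le\bigl(2\langle u,u-Pu\rangle\bigr)^{1/2}\le2\rho^{1/4}.
\]
Lemma~\ref{l:cut} thus applies to all levels $t$ outside a set of measure $Cr^{3d}$. With probability $1-o(1)$, there is consequently a constant $\bar u\in[0,1]$ with $\int_{X'}|u-\bar u|\le Cr^{1/2}$.

For $0\le t<\tau$, consider the event that the chain is in $V$ at time $t$ and avoids $V$ for the next $\tau$ steps. These events are disjoint and have equal measure, hence measure at most $1/\tau$. By (P), a chain started in $V$ does not meet $V$ at times $10,\dots,3n$. Considering its last visit before time ten, we get $\int_VP^{3n}u\le10/\tau$.

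Start the chain uniformly in $V$. Then $x_{3n}\in X'$, and by Lemma~\ref{l:spread} its density has $L^2$ norm at most $\Lambda$, with probability $1-o(1)$. So $\bar u\le10/K+\Lambda r^{1/4}$, and $\E\int_Yu\le10/K+o(1)$.

It remains to freeze $h_*$. By (K1), the chain can be coupled with the orbit of the fixed map $Sh$ until two of its points come within $20\rho$ of each other. By \eqref{e:loop}, this happens before time $\tau$ with probability at most $\tau^2\Lambda\rho^d=o(1)$. As $Sh$ is the first return map of $T_0\theta h$ to $Y$, some realization of $h$ has the required property.
\end{proof}

\section{Genericity of predictive pairs $(T,f)$}\label{sec:gen}

\subsection{Maps with an island are dense in $\cN$}\label{ss:island}

A generic element of $\Diff$ is transitive \cite{BC}. A transitive element without a dominated splitting is a limit in $\Diff$ of maps with a periodic point at which the return derivative is the identity \cite[Theorem~6]{BDP}. Smooth maps are dense in $\Diff$ \cite{Av}. After a sufficiently close smooth approximation, a small local correction restores the periodic point and its derivative.

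Rescaled to a small ball around that point, the return map is $C^\infty$ close to the identity. Cutting it off and correcting the volume by Moser's method \cite{Mo} makes it the identity on a smaller ball, by a $C^1$ small perturbation. So smooth maps with an island are dense in $\cN$. This consequence is also noted in \cite{ACW}.

\subsection{The exponents can be reduced while keeping an island}

The next lemma uses the Ma\~n\'e--Bochi idea of exchanging expanded and contracted directions \cite{Bo}. What matters is that $Q$ does not depend on $\lambda$.

\begin{lemma}\label{l:exp}
Let $T_0$ have an island, with cube $Q$ as in section~\ref{sec:hit}. For every $\lambda>0$ there are smooth $T_1\in\Diff$, arbitrarily close to $T_0$ and equal to it on the copies of $Q$, such that $\int\log\|DT_1^N\|\,d\mu\le\lambda N$ for all large $N$.
\end{lemma}

\begin{proof}
Choose $q$ and $K$ large, then $\kappa$ small, then $J$ large. Let $T=T_0\theta h$ come from Proposition~\ref{p:hit}, with $W=0$ and any permitted $V$. Let $Z$ be the invariant set of points that visit $V$ infinitely often. Then $\mu(Y\setminus Z)\le11/K$, and $\log\|DT\|=O(\alpha)$ outside $Y$.

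For $J$ steps after a visit to $V$, the orbit avoids $Q$ and its derivative stays bounded. A move from Lemma~\ref{l:insert} can therefore be spread along these steps, with a perturbation of size $C(\kappa)/J$.

On the aperiodic part of $Z$ take a Rokhlin tower of height $qN_0$ that misses measure at most $\kappa$. If $N_0$ is large, then after discarding measure $\kappa$ every column visits $V$ in the first half of each of its $q$ windows of length $N_0$. Choose one such visit per window. The visits divide the derivative along the column into blocks $A_0,\dots,A_q$. In each block, the logarithms of the singular values lie in an interval of length $CN_0$.

There are rotations $O_i$ such that $A_qO_q\cdots O_1A_0$ has the same property. Indeed, at each stage match the singular directions of the product with those of the next block in reverse order. An increasing and a decreasing vector, each of oscillation at most $CN_0$, have a sum of oscillation at most $CN_0$. As the determinant has modulus one, the product has norm at most $e^{CN_0}$.

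Cover the periodic part of $Z$, up to measure $\kappa$, by finitely many towers whose heights are the periods. The return derivative there is the identity almost everywhere, by Lebesgue's density theorem. Approximate all bases by finitely many small open sets with disjoint levels, on which the blocks are nearly constant. Insert the rotations by Lemma~\ref{l:insert}, at a very small scale. The resulting map $T_1$ has the same towers, and the insertions fail on a fraction $O(q\kappa)$ of each base.

Cut each orbit into passages through the towers and single steps outside them. Subadditivity and the ergodic theorem give
\[
\lim_{N\to\infty}\frac1N\int\log\|DT_1^N\|\,d\mu\le C(1/q+q\kappa+1/K+\alpha)<\lambda.\qedhere
\]
\end{proof}

\subsection{A single periodic tower fills almost everything}

\begin{proof}[Proof of the Tower theorem]
By section~\ref{ss:island}, it suffices to approximate a smooth $T_0$ with an island. Shrink the island to measure less than $\ep/2$, and fix a second island inside its cube. It is an island for every map $T_1$ from Lemma~\ref{l:exp}. From now on $B,Q,\Xi,Y$ refer to the second island.

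The parameters are chosen in this order: a large $K$; small $\beta$ and $\kappa$; a small $\lambda$; a map $T_1$ from Lemma~\ref{l:exp} and a large $N$; a large $J$.

\textbf{1. The pipe.}
For small $a$, take an embedded closed tube of radius comparable to $a$ in $B$. It follows the $x_1$-axis in $\{|x|\le3\}\setminus Q$, winds back and forth inside $Q$ over a length at least $ca^{1-d}$, and closes up along a fixed curve in $\{|x|>3\}$. Give it volume-preserving tubular coordinates $\Psi(s,y)$, $|y|<a$, with $\|D^j\Psi\|\le C_ja^{1-j}$. They are obtained from ordinary tubular coordinates by reparametrizing $y_1$.

Let $W=\Psi_*(\beta a\,\chi(y/a)\,\partial_s)$, where $\chi\geq0$ is a bump function equal to one for $|y|\le1/2$. This field is divergence-free, and $\|W\|_{C^1}\le C\beta$.

Let $V_0$ be a coordinate cube of side $\beta a/2$ on the axis, in one copy of $Q$, at the beginning of the winding part. Choose $a$ such that $\mu(V_0)=v:=\rho^{1/2}$. Then $|W|\le\alpha^3$. The images $V_t=(T_1\theta)^tV_0$ are translates in tubular coordinates for $0\le t\le L$, where
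\[
L\ge c_1/v
\]
and $c_1>0$ depends only on $\beta$ and the island. Identify each $V_t$ with $I$. The enlarged cubes $V_t^+$ corresponding to $I^+$ are disjoint.

An orbit starting in $V_L$ follows the tube out of $Q$. After that its first coordinate does not decrease before it reaches $Y$, which almost every such orbit does by recurrence. The first entrance map therefore takes $V_L$ bijectively, modulo null sets, to a set $V$ permitted in Proposition~\ref{p:hit}. Let $T=T_1\theta h$ be the map from that proposition.

The return time to $Y$ has integral at most one. So $\lceil K/v\rceil$ returns take at most $K^2/v$ steps, outside a set of measure $2/K$. A return to $Y$ that lands in $V$ is preceded by a visit to $V_L$. If $\tau$ denotes the return time to $V_L$, Kac's tower decomposition gives
\begin{equation}\label{e:mass}
\int_{V_L}\min(\tau,K^2/v)\,d\mu\ge1-\ep/2-14/K .
\end{equation}

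\textbf{2. The distortion between two passages.}
As $J\to\infty$, the map $h$ tends to the identity, and the part of the tube outside $Q$ shrinks to a curve. Inside $Q$, the map $T^N$ is a shear in tubular coordinates, or the identity, except on a set of measure $o(1)$. Therefore
\[
\int\log\|DT^N\|\,d\mu\le\lambda N+\log(CN)+o(1)\le2\lambda N .
\]
By Kac's formula and Markov's inequality, all $x\in V_L$ outside a fraction $O(\kappa)$ satisfy
\[
\tau(x)\le\frac1{\kappa v},\qquad \frac1N\sum_{t<\tau(x)}\log\|DT^N(T^tx)\|\le\frac{2\lambda}{\kappa v}.
\]
We may also require that, before returning, their orbits avoid the $2\kappa$-neighborhood of $\partial V_0$ in the coordinates of $I$. This neighborhood has measure $O(\kappa)v$, and each of its points lies on at most one excursion.

Average over the $N$ ways of cutting an orbit segment into blocks of length $N$. This shows that the derivative along every subsegment of such an excursion is at most $b=\exp(3\lambda/(\kappa v))$. Both $\tau(x)$ and $\|T\|_{C^{10}}$ are at most a power of $1/\rho$, and hence less than $b$. By variation of constants, the bound $2b$ persists on a ball of radius $b^{-C}$ around $x$. The derivatives up to order ten are at most $b^C$ there. Here $C$ depends only on $d$.

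Put $m=\lceil C_1\lambda/(\kappa v)\rceil$, with $C_1=C_1(d)$ large. Let $U\subset V_L\cong I$ be the union of the $2^{-m}$-cells that contain such a point. Each of these cells first enters $V_0^+$ at a single time, and lands inside $V_0$. Until then its iterates have diameter at most $2^{-m/2}$. The entrance map $R:U\to V_0\cong I$ satisfies the hypotheses of Proposition~\ref{p:cycle}.

\textbf{3. Closing the cycle.}
Spread the move $H$ from Proposition~\ref{p:cycle} along $V_0^+,\dots,V_{L-1}^+$. The $C^1$ size of this perturbation is at most
\[
C(\kappa)\,m/L\le C(\kappa,\beta)\,\lambda .
\]
The constant does not depend on $T_1$, $N$ or $J$, so the size is as small as we wish by the choice of $\lambda$.

The new map $T'$ has the same return times to $V_L$ on $U$, and its return map there is $HR$. Let $F$ be one of the cyclically permuted cubes, and let $\ell$ be the sum of their return times. Then $T'^\ell F=F$, and the first $\ell$ iterates of $F$ are disjoint. Their diameters tend to zero as $J\to\infty$. The cubes miss a fraction $O(\sqrt\kappa)$ of $V_L$. By \eqref{e:mass}, the tower has measure at least
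\[
1-\ep/2-14/K-O(\sqrt\kappa)K^2>1-\ep.\qedhere
\]
\end{proof}

\subsection{The generic dichotomy}

\begin{proof}[Proof of the Koopman--Takens theorem for diffeomorphisms]
Let $\mathcal O_j$ be the set of $T\in\cN$ that have a tower of disjoint compact sets $F,\dots,T^{\ell-1}F$, of total measure greater than $1-1/j$, with
\[
\operatorname{diam}(T^tF\cup T^{t+\ell}F)<1/j\qquad(0\le t<\ell).
\]
This set is open, and it is dense in $\cN$ by the Tower theorem. Let $T\in\bigcap_j\mathcal O_j$, with tower heights $\ell_j$. Every continuous function $\phi$ is approximated in $L^2_\mu$ by functions constant on the levels, and $\phi\circ T^{\ell_j}\to\phi$ in $L^2_\mu$. Since $\ell_j\to\infty$, the map $T$ is rigid and of rank one. Its spectrum is singular by the Riemann--Lebesgue lemma.

The union of $\cN$ and the set of maps with a dominated splitting is open and dense. Hence (a)$\Rightarrow$(c) holds generically. Proposition~\ref{p:filter} and the observation after it give (c)$\Rightarrow$(d) and (c)$\Rightarrow$(f), and (d)$\Rightarrow$(e) is clear.

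A predictive observable is a cyclic vector, whereas positive entropy forces a Lebesgue spectral component of infinite multiplicity \cite{Ro}. So (e)$\Rightarrow$(b). Under (f), every indicator function is measurable with respect to its own past, so every two-set partition has zero entropy. So (f)$\Rightarrow$(b). Finally, a dominated splitting implies positive entropy \cite[Corollary~1]{ACW}, which is (b)$\Rightarrow$(a).

If the tangent bundle has no proper nonzero subbundle, then $\cN=\Diff$. The G$_\delta$ set of predictive pairs is then dense.
\end{proof}

\section{Discussion and outlook}\label{sec:out}

For generic conservative $C^1$ systems, entropy is the only obstruction to linear reconstruction from a scalar time series. When it vanishes, the mean squared error of the Wiener filter tends to zero for every square-integrable observable. Moreover, the delays of a typical smooth observable span a dense subspace. Genericity cannot be dropped: the affine twist map studied in \cite{KK} has zero entropy and infinite spectral multiplicity.

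We obtain no rate of convergence in the delay depth, and our towers may be extremely high. The result does not extend to the $C^\infty$ topology, where KAM theory gives open sets of nonergodic maps. It would be interesting to know whether it holds in some H\"older class $C^{1+\gamma}$. Symplectic maps in dimension at least four would require a substitute for Lemma~\ref{l:rearr}, which uses the flexibility of volume forms.

\appendix
\section{Proof of Lemma~\ref{l:rearr}}\label{app}

Let $I'\subset I$ be a closed concentric cube with the core in its interior. All bounds below depend only on $C_0,\kappa,d$.

We first ignore the volume. Each $e_i(I)$ contains a ball of definite radius around $e_i(z)$, where $z$ is the center of $I$. Shrink $e_i(I')$ by a dilation in the coordinates $e_i$. Inside that ball, deform the shrunken embedding to its affine part, and then to a fixed small multiple of the identity or of a fixed reflection, according to its orientation. Do the same for the $e_i'$.

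The source centers are uniformly separated, and so are the target centers. After a small shift of the former, their union is uniformly separated as well. We may take the shrunken cubes much smaller than this separation. Divide the indices into boundedly many classes whose members are far apart compared with $C_0$. Class by class, translate the cubes to their targets along paths of bounded length that avoid all other cubes. This is possible since $d\ge2$. Finally, reverse the deformations of the $e_i'$.

We obtain an isotopy $\psi_t$, $0\le t\le1$, with $\psi_1e_i=e_i'$ on $I'$. Its velocity field $\xi_t$ is bounded in $C^8$ and supported within bounded distance of $\bigcup e_i(I)$.

Let $\Omega$ be the standard volume form. Then
\[
\psi_t^*\Omega=\Omega+d\sigma_t,\qquad \sigma_t=\int_0^t\psi_u^*(\iota_{\xi_u}\Omega)\,du .
\]
The form $\sigma_1$ is closed on each $e_i(I')$. By the Poincar\'e lemma and a cutoff, there is a form $\zeta$ supported in $\bigcup e_i(I')$ with $d\zeta=\sigma_1$ near the images of the core. Replace $\sigma_t$ by $\sigma_t-t\,d\zeta$.

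For each $t$ apply Moser's method \cite{Mo}. Define fields $\upsilon_{t,u}$ by $\iota_{\upsilon_{t,u}}(\Omega+u\,d\sigma_t)=-\sigma_t$, and let $c_t$ be their flow from $u=0$ to $u=1$. The forms $\Omega+u\,d\sigma_t$ are uniformly positive, being convex combinations of $\Omega$ and $\psi_t^*\Omega$. Then $\psi_tc_t$ preserves $\Omega$, $c_0=\id$, and $c_1$ is the identity on the images of the core.

These formulas lose at most five derivatives and do not enlarge the support beyond the stated neighborhood. So the isotopy $\psi_tc_t$ has a velocity field bounded in $C^1$, and $H=\psi_1c_1$ is the required move. For affine embeddings, every object above is bounded in every $C^j$ norm. \qed

\end{document}
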